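\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,enumerate}
\DeclareFontEncoding{OT2}{}{}
\newcommand{\textcyr}[1]{{\fontencoding{OT2}\fontfamily{wncyr}\fontseries{m}\fontshape{n}\selectfont #1}}
\newcommand{\Sha}{{\mbox{\textcyr{Sh}}}}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Mat}{Mat}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fa}{\mathfrak{a}}
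\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fQ}{\mathfrak{Q}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{On testing for congruent numbers in subexponential time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Tunnell's criterion for a squarefree integer $n$ to be a congruent number is the vanishing of $L(E_n,1)$, where $E_n\colon y^2=x^3-n^2x$. The fastest known tests of this criterion take time $n^{1/2+o(1)}$. Assuming the generalized Riemann hypothesis, we show that it can be tested in expected time $O(n^\varepsilon)$ for every $\varepsilon>0$. Under the Birch--Swinnerton-Dyer conjecture the same method finds the rank of $E_n(\QQ)$.

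The proof is by descent. For suitable fixed primes $\ell$ we compute the $\ell^j$-Selmer group of $E_n$ in time polynomial in $\ell^j$ and subexponential in $\log n$.
\end{abstract}

\maketitle

\section{Introduction}

Let $n$ be a squarefree positive integer and let $E_n$ be the curve $y^2=x^3-n^2x$. We call $n$ \emph{congruent} if $E_n(\QQ)$ is infinite. This article deals with two questions.
\begin{enumerate}
\item How quickly can one tell whether $n$ is \emph{congruent}?
\item How quickly can one carry out a descent of large prime power order on $E_n$?
\end{enumerate}

Coates and Wiles \cite{CW} proved that $L(E_n,1)=0$ if $n$ is \emph{congruent}, and the Birch--Swinnerton-Dyer conjecture (BSD) predicts the converse. Tunnell \cite{Tu} expressed $L(E_n,1)$ in terms of numbers of lattice points on ellipsoids. Bach and Ryan \cite{BR} showed how to test his criterion in time $n^{1/2+o(1)}$. To our knowledge no smaller exponent has been obtained for a classical algorithm, even conditionally.

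Descent is much faster when it succeeds. Bruin and Hemenway \cite{BH} consider the sets
\[W(e)=\{p\equiv1\bmod 8\text{ prime}:\ \Sha(E_p)[2]\subset 2^{e-1}\Sha(E_p)\}.\]
A prime $p\equiv 1\pmod 8$ that lies outside one of them is not \emph{congruent}. They describe $W(3)$ by residue symbols and thereby settle primes with $200$ digits, which, as they point out, the analytic method cannot reach. However, no $2$-power descent of fixed depth settles all $n$, since $\Sha(E_n)[2^\infty]$ has unbounded exponent \cite{Sm}.

We show that descents whose depth grows with $n$ always decide Tunnell's criterion, and do so faster than any power of $n$. By GRH we mean the Riemann hypothesis for Hecke $L$-functions. Algorithms are classical and may use random bits. The randomness affects the running time, counted in bit operations, but not the answer.

\begin{theoremA}
Assume GRH. For every $\varepsilon>0$ there is an algorithm that, given a squarefree $n$, decides whether $L(E_n,1)=0$ in expected time $O_\varepsilon(n^\varepsilon)$.
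\end{theoremA}

We deduce this from the following answer to the second question. We assume $n\geq 16$ throughout.

\begin{theoremB}
Assume GRH. There is an absolute constant $C$ with the following property. For every prime $\ell\equiv5\pmod 8$ with $\ell\geq29$ there is an algorithm that, given a squarefree $n$ and $j\geq1$, computes the structure of $\Sel^{\ell^j}(E_n/\QQ)$ in expected time
\[(\ell^j)^{C\ell}\exp\big(O_\ell(\sqrt{\log n\log\log n})\big).\]
\end{theoremB}

It matters that the exponent $C\ell$ is only linear in $\ell$, because Theorem~A depends on the divergence of $\sum1/\ell$.

\begin{remark}
The constants are enormous and we make no claim of practicality. The algorithm does not produce rational points, so concluding that $n$ \emph{is} congruent still requires a finiteness hypothesis on $\Sha(E_n)$. We prove nothing about the densities of the sets $W(e)$.
\end{remark}

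\section{Implications}

We assume GRH from now on. We use the following case of Rubin's theorem \cite[Theorem~11.1]{Ru}.
\begin{enumerate}[(i)]
\item If $L(E_n,1)=0$ then $\Sel^{\ell^\infty}(E_n/\QQ)$ is infinite for every odd $\ell$.
\item If $L(E_n,1)\neq0$ then $E_n(\QQ)$ and $\Sha(E_n)$ are finite, and the odd part of $\#\Sha(E_n)$ is as predicted by BSD.
\end{enumerate}
In case (ii), the odd part of $\#\Sha(E_n)$ divides the square of Tunnell's coefficient \cite{Tu}, so it is $O(n^2)$.

\begin{proof}[Proof of Theorem~A, assuming Theorem~B]
Fix $A\geq3$. Choose finitely many primes $\ell$ as in Theorem~B with $\sum1/\ell>2AC/\varepsilon$ and put
\[j_\ell=\left\lceil\frac{\varepsilon\log n}{2C\ell\log\ell}\right\rceil.\]
Then $\prod\ell^{j_\ell}>n^A$, and the groups $\Sel^{\ell^{j_\ell}}(E_n/\QQ)$ can all be computed in expected time $n^{\varepsilon/2+o(1)}$. Let $r(n)$ be the minimum, over these $\ell$, of the number of cyclic factors of order $\ell^{j_\ell}$ in this group.

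Since $E_n(\QQ)[\ell]=0$, the $\ell^j$-Selmer group is the $\ell^j$-torsion of the $\ell^\infty$-Selmer group. If $L(E_n,1)=0$ then (i) gives $r(n)\geq1$. If $L(E_n,1)\neq0$ and $r(n)\geq1$ then $\prod\ell^{j_\ell}$ divides $\#\Sha(E_n)$, which contradicts (ii) for large $n$. Small $n$ are dealt with by Tunnell's formula.
\end{proof}

Together with (i) and (ii), this gives the following.

\begin{corollary}
If $\Sha(E_n)[\ell^\infty]$ is finite for some odd prime $\ell$, then the algorithm of Theorem~A decides whether $n$ is \emph{congruent}.
\end{corollary}

\begin{corollary}
For all $A,\varepsilon>0$ there is an algorithm that runs in expected time $O(n^\varepsilon)$ and returns an upper bound for the rank of $E_n(\QQ)$, which equals the rank whenever $\#\Sha(E_n)\leq n^A$.
\end{corollary}
\begin{proof}
The rank is at most $r(n)$. If it is smaller, then $\Sha(E_n)$ has an element of order $\prod\ell^{j_\ell}>n^A$.
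\end{proof}

The full BSD conjecture implies such a bound on $\#\Sha(E_n)$, with a fixed $A$; see \cite{GS}. Although we only use odd descents, we also get a result on the sets of Bruin and Hemenway.

\begin{corollary}
One can decide in expected time $O_\varepsilon(p^\varepsilon)$ whether a prime $p\equiv 1\pmod 8$ lies in $W(e)$ for all $e$.
\end{corollary}
\begin{proof}
The $2$-Selmer group of $E_p$ has rank $2$ modulo torsion points. If $L(E_p,1)\neq0$ then $\Sha(E_p)$ is finite of even order, so $p$ lies outside some $W(e)$. If $L(E_p,1)=0$ then $\Sel^{2^\infty}(E_p/\QQ)$ is infinite by a theorem of Burungale and Tian \cite{BuT}. Its quotient by the divisible subgroup is then cyclic, and hence trivial because of the Cassels--Tate pairing.
\end{proof}

\section{Some related results}

For class groups of quadratic fields, Gauss's algorithm finds the whole $2$-primary part in probabilistic polynomial time once the discriminant is factored \cite{La,BS}. For elliptic curves with rational $2$-torsion, higher $2$-power descents are described in \cite{SD,Fi}. Second descents for isogenies of odd degree are treated in \cite{CM}.

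The direct way to perform an $m$-descent is to compute class groups and units of fields generated by $m$-torsion points \cite{CFOSS}. By a recent theorem of de Boer, Pellet-Mary and Wesolowski \cite{BPW} this provably takes time subexponential in the logarithm of the discriminant. For $E_n$ that logarithm is at least of order $m\log n$, so the resulting bound is $n^{o(1)}$ only if $m=o(\log n)$. The least common multiple of such $m$ is $n^{o(1)}$, which is too small to exclude a large $\Sha(E_n)$. We will use \cite{BPW} only for fields of bounded degree.

Several of our other ingredients are known. The symbols of Section~\ref{S:symbols} are those of Bloch's group $V(E)$ \cite{Bl}, and the fillings of Section~\ref{S:fillings} are trivializations of their Galois symbols \cite{So}. The degree reduction in Lemma~\ref{L:euclid} is an elliptic version of arguments of Bass--Tate \cite{BaT} and Rosset--Tate \cite{RT}. Splitting an algebra by reducing a maximal order is the method of \cite{CFOSS,IRS}. The iteration in Section~\ref{S:selmer} follows the higher genus theory of Gras \cite{Gr}. What is new is the recursion of Section~\ref{S:recursion} and its use for Selmer groups.

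\section{Preliminaries}

We fix $\ell$ and $j$ as in Theorem~B and write $m=\ell^j$. Let $K=\QQ(i)$, let $\cO=\ZZ[i]$ and factor $\ell=\pi\bar\pi$. Let $\psi\colon G_K\to\ZZ_\ell^\times$ give the action on $E_n[\pi^\infty]$ and put $L_e=K(E_n[\pi^e])$.

We recall some facts from the theory of complex multiplication. The character $\psi$ is the product of the character for $n=1$ and the character of $K(\sqrt n)$. It is unramified outside $2\pi n$. At a prime other than $\pi$ dividing $2n$, inertia maps onto a nontrivial subgroup of $\mu_4$. On inertia at $\pi$ it is the cyclotomic character, multiplied by a quadratic character if $\ell\mid n$. As $(\ell+1)/2$ is prime to $\ell-1$, in either case $L_e/K$ has group $(\ZZ/\ell^e)^\times$ and is totally ramified at $\pi$. Ramification at $\bar\pi$ shows that $\mu_\ell\not\subset L_e$.

Let $F$ be the field with $K\subset F\subset L_1$ and $[L_1:F]=4$. It does not depend on $n$. Let $\eta\colon G_F\to\mu_4\subset\ZZ_\ell^\times$ be the character congruent to $\psi$. We call a prime of $F$ \emph{split} if it splits completely in $L_1$, and \emph{nonsplit} otherwise.

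\begin{lemma}\label{L:bad}
All primes dividing $2\ell n$ are nonsplit.
\end{lemma}
\begin{proof}
Those dividing $2\pi n$ ramify in $L_1/F$. Suppose $\ell\nmid n$ and write $\ell=a^2+b^2$ with $a>0$ odd. Frobenius at $\bar\pi$ acts on $E_n[\pi]$ as $\pm2a$, and $\big(\frac{\pm2a}{\ell}\big)=\big(\frac{2}{\ell}\big)\big(\frac{\ell}{a}\big)=-1$. So the decomposition group of $\bar\pi$ in $\Gal(L_1/K)$ contains $-1$.
\end{proof}

The character $\eta^2$ cuts out a field $F(\sqrt{D_0})$ that is independent of $n$ and ramified at $\pi$. Each ideal class of $F$ therefore contains a prime that is inert in it, so we can choose $D_0\in\cO_F$ with only nonsplit prime factors. We put $D=nD_0$ and work with the twist
\[E\colon y^2=x^3-D^2x\]
over $F$. We write $M_e=E[\pi^e]$. The group $G_F$ acts on $M_e$ by $\psi\eta^2$, and $F(M_e)=L_e$. We fix a generator $T$ of $M_1$ and put $F_1=F(E[\ell])=L_1(\mu_\ell)$. The degree $[F_1:F]$ is prime to $\ell$.

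Because $L_{j+1}/L_1$ is totally ramified at $\pi$, the effective Chebotarev theorem \cite{LO} gives a set $S_0$ of primes of $F$, of norm $(m\log n)^{O(1)}$ and completely split in $L_{j+1}$, such that the primes above them generate $\Cl(L_1)/\ell$. Let $S\supset S_0$ be any finite set of primes of $F$ that split completely in $L_{j+1}$.

The \emph{size} of an object is its length in bits. Let $s$ be $m$ plus the size of $S$. Constants in $O(\cdot)$ and exponents in the word \emph{polynomial} are absolute. We write $\cL$ for any quantity $\exp(O_\ell(\sqrt{\log n\log\log n}))$; this absorbs factors that depend only on $\ell$.

\begin{definition}
An operation is \emph{economical} if, on input of size $H$, it takes expected time $(H+s)^{O(1)}\cL$ and its output has size at most $\ell^{O(1)}H+s^{O(1)}\cL$.
\end{definition}

In fields and algebras of dimension $\ell^{O(1)}$, arithmetic, linear algebra, lattice reduction and factorization of polynomials are economical \cite{Le}. We can factor integers of size $O_\ell(\log n)$ in time $\cL$ \cite{LP}. Most integers we meet are far too large to factor, so we rely on the following tools.

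\begin{enumerate}[(T1)]
\item An order in a semisimple algebra can be made maximal at given primes in probabilistic polynomial time \cite{IR}.
\item Given ideals of an order in a number field, one can find in polynomial time an overorder and pairwise coprime invertible ideals in it, such that each given ideal is a product of their powers \cite{Ge}. We call this a \emph{coprime base}. In particular, one can extract the part of an ideal supported on the primes that divide another ideal. Since the results are overorders and divisors of the input, their sizes stay under control. Valuations of ideals always refer to the maximal order, which need not be known.
\item For a field of degree $O_\ell(1)$ and discriminant $n^{O_\ell(1)}$, one can compute the class group and the units, and express an ideal of norm $n^{O_\ell(1)}$ as a principal ideal times a product of class group generators, in expected time $\cL$ \cite[Part~2]{BPW}. Larger ideals are first reduced by lattice reduction. Elements are returned as power products. We only need them modulo $\ell$-th powers, so we can reduce the exponents and multiply out.
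\item If the maximal order of $k$ and its ramified primes are known, then the root of an ideal $\fa=\fc^t$ can be found in polynomial time. Indeed, remove the ramified primes. The least positive integer $a\in\fa$ is then a power $c^t$. The part $\fa'$ of $\fa$ that is prime to $a\fa^{-1}$ has root $\fa'+(c)$. Remove $\fa'$ and repeat, at most $[k:\QQ]$ times.
\end{enumerate}

We also need to find primes in ideal classes, without knowing the class group. A related result for maximal orders is in \cite[Part~1]{BPW}.

\begin{lemma}\label{L:sample}
Let $\fb$ be an invertible fractional ideal of an order $A$ in a number field $k\supset F$ of degree $d$ over $\QQ$.
\begin{enumerate}[(a)]
\item If $d\leq\ell^{O(1)}$, then one can economically find $y\in k^\times$ with $(y)=\fb\fq$, where $\fq$ has prime norm. If some prime of $k$ above $\pi$ has ramification index over $F$ not divisible by $4$, then one can arrange that $\fq$ lies over a nonsplit prime.
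\item If $k=L_j$ and $A$ is maximal, then one can find such a $y$ in expected polynomial time, with $\fq$ split in $L_{j+1}$ and $\log N\fq\leq(m\log n)^{O(1)}$.
\end{enumerate}
In both cases $\fq$ can be taken prime to $2\ell n$.
\end{lemma}

\begin{proof}
Make $A$ maximal at $\ell$ and let $f=[\cO_k:A]$. Let $k'$ be $kL_1$ in case (a) and $L_{j+1}$ in case (b), and let $\fm$ be $2\ell nf$ times the conductor of $k'/k$. Write $Z$ for any quantity with $\log Z\leq d^{O(1)}\log(n|\disc A|)$. For a parameter $X$ put $r=(XN\fb)^{1/d}$. We pick a random point of the polydisc $\{|y|_v\leq r\}$ in $k\otimes\RR$, round it to a point $y\in\fb$ using a reduced basis, and test $y$. The basis vectors have length at most $Z(N\fb)^{1/d}$.

Choose a smooth product function $0\leq w\leq1$ on $(k\otimes\RR)^\times$, supported where $d^{-2}\leq|y|_v\leq1-d^{-2}$, whose integral is a fixed positive proportion of the volume of the unit polydisc. For a generator $y_0$ of $\fb\cO_k/\fm\fb$, consider
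\[\sum_{y\equiv y_0}\Lambda_k(y\fb^{-1})\,w(y/r),\]
where $\Lambda_k$ is the von Mangoldt function. Expand the weight in Hecke characters modulo $\fm$ and apply the explicit formula. By the class number formula, the trivial character contributes $N\fm/(\varphi(\fm)\kappa)$ times the expected value of $\sum_{y\equiv y_0}w(y/r)$, where $\kappa$ is the residue of $\zeta_k$. This is at least $X/Z$. Nonzero vectors of the unit lattice have length at least $\exp(-d^{O(1)})$, so a unit ball contains the archimedean parameters of at most $Z$ characters. By GRH and the rapid decay of the transform of $w$, the error is at most $X^{1/2}Z$. Ideals whose norm is not prime contribute no more. So the main term dominates for a suitable $X$ with $\log X\leq d^{O(1)}\log(n|\disc A|)$.

The Frobenius of $y\fb^{-1}$ in $k'/k$ depends only on $y_0$. Varying $y_0$ at a prime above $\pi$, where $A$ is maximal, makes it run uniformly through a coset of the inertia group. That group is nontrivial under the extra hypothesis in (a), and is all of $\Gal(k'/k)$ in (b). Summing over the classes $y_0$ contained in $\fb$, we see that a trial succeeds with probability
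\[\gg\frac{1}{[k':k]\,\kappa\log X}\prod_{p\mid f}(1-1/p)^d.\]
The product is $1$ in case (b) and is $\gg_\ell1/\log(2f)$ in case (a).

It remains to bound $\kappa$. Under GRH we have $\log\kappa\leq O(1)+\sum_{N\fP^a\leq x}1/(aN\fP^a)$ for some $x=(\log|\disc k|)^{O(1)}$; see \cite{Ba}. In case (a) this gives $\kappa\ll_\ell(\log x)^d$, which suffices. In case (b) the prime above $\pi$ contributes $O(1)$. For any other $\fP$, the norm of $\fP^a$ to $K$ has a generator $1+\pi^j\beta$ with $0\neq\beta\in\cO$, and each such ideal occurs with total weight at most $[L_j:K]\leq m$. The sum is thus at most $O(1)+m\sum_\beta N(1+\pi^j\beta)^{-1}\ll\log x$, so $\kappa\leq x^{O(1)}$.
\end{proof}

We apply the lemma to \'etale algebras one factor at a time.

\section{Symbols and their residues}\label{S:symbols}

Let $\Lambda$ be the free $\cO$-module with basis $(P)$ for $P\in E(\bar F)$, and let $u\colon\Lambda\to E(\bar F)$ be the summation map. A \emph{chain} is a Galois invariant element of $\Lambda\otimes_\ZZ\bar F^\times$. Its \emph{support} is the set of points that occur in it. Chains are generated over $\cO$ by the symbols
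\[[P,z]_k=\sum_{\iota\colon k\to\bar F}(\iota P)\otimes\iota z,\]
where $k$ is an \'etale $F$-algebra, $P\in E(k)$ and $z\in k^\times$. For an extension $k'/k$ we have $[P,y]_{k'}=[P,N_{k'/k}y]_k$. For a prime $\fp\nmid2\ell D$ we define an $\cO$-linear \emph{residue} map by
\[\res_\fp[P,z]_k=\sum_{\fP\mid\fp}v_\fP(z)\Tr_{\FF_\fP/\FF_\fp}(P\bmod\fP)\in E(\FF_\fp).\]
We call the following chains \emph{relations}.
\begin{enumerate}[(I)]
\item $\sum\alpha_\nu[P_\nu,z]_k$, where $\alpha_\nu\in\cO$ and $\sum\alpha_\nu P_\nu=O$ in $E(k)$.
\item $\sum_P[P,\partial_P(f,g)]_{k(P)}$, where $k/F$ is multiquadratic of degree at most $8$ and $f,g\in k(E)^\times$. Here $P$ runs over closed points and $\partial_P(f,g)=\pm(f^{\ord_Pg}/g^{\ord_Pf})(P)$ is the tame symbol.
\end{enumerate}
Such a relation \emph{involves} the conjugates of the $P_\nu$, or of the zeros and poles of $f$ and $g$. We write $c\sim c'$ if $c-c'$ is an $\cO$-linear combination of relations.

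Relations have residue zero. This is clear for (I). For (II), consider the smooth model of $E$ at a prime of $k$. The divisors of the horizontal tame symbols add up to minus the divisor of the tame symbol along the special fibre, and that divisor has sum zero by Abel's theorem.

We call a point \emph{tame} if the ramification indices in its field of definition are prime to $\ell$ above all split primes. Sums of tame points are tame. So are their preimages under $\pi$, and points of degree less than $\ell$ over a multiquadratic extension of $F$. We say that $c$ is transformed into $c'$ \emph{in width $w$} if we pass from $c$ to $c'$ by adding multiples of relations one at a time, in such a way that each relation and each intermediate chain involves at most $w$ points, all of them tame.

For $x\in F$ with $x^3\neq D^2x$, let $F_x=F[y]/(y^2-x^3+D^2x)$, with conjugation denoted by a bar, and let $Q=(x,y)\in E(F_x)$. Then $\bar Q=-Q$. A \emph{standard symbol} is a symbol $[Q,z]_{F_x}$ with $z\bar z=1$. For any $z\in F_x^\times$ we have
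\begin{equation}\label{E:normone}
2[Q,z]_{F_x}\sim[Q,z/\bar z]_{F_x}.
\end{equation}

\begin{lemma}\label{L:euclid}
Let $k/F$ be multiquadratic of degree at most $8$, let $P$ be a tame point of degree at most $\ell$ over $k$, and let $z\in k(P)^\times$. Then $4[P,z]_{k(P)}$ can be transformed in width $O(\ell)$, by $\ell^{O(1)}$ relations, into a sum of $O(\ell)$ standard symbols. Each object that occurs arises from the input by $O(\log\ell)$ successive economical operations.
\end{lemma}
\begin{proof}
Let $P$ have degree $d\geq3$ over $k$ and put $d'=\lfloor d/2\rfloor+1<d$. By counting dimensions we find a nonzero $f\in H^0(E_k,(d+1)O)$ with $f(P)=0$, and $g_1,g_2\in H^0(E_k,d'O)$, not both zero, with $g_1(P)=zg_2(P)$. Since $d'<d$, neither $g_\nu$ vanishes at $P$. Adding the relation for $(f,g_1/g_2)$ cancels $[P,z]$. It introduces symbols at the zeros of $g_1$ and of $g_2$, at the remaining zero of $f$, which is $k$-rational, and at $O$. We discard the last by (I) and repeat until all points have degree at most $2$ over $k$. This takes $O(\log\ell)$ generations, and all new points are tame.

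Put $\omega(1)=1$, $\omega(2)=2$ and $\omega(d)=6d-13$ for $d\geq3$. This function is superadditive and satisfies $\omega(d)\geq2\omega(d')+1$. Hence the sum of $\omega(\deg P)$ over the pending symbols never increases, which bounds the width.

The points now have degree at most $16<\ell$ over $F$. We apply the same procedure over $F$ to reach degree at most $2$. For a quadratic point we have $2[P,z]\sim[P-\bar P,z]+[P+\bar P,z\bar z]_F$. Both of these points have $x$-coordinate in $F\cup\{\infty\}$. After one more doubling, symbols at $2$-torsion points are relations and the others become standard by \eqref{E:normone}.
\end{proof}

Residues of a standard symbol can be described without factoring. Let $\fb\subset\cO_F$ be the denominator of $z+\bar z$, with the primes dividing $2\ell D$ removed. A prime $\fp\mid\fb$ splits in $F_x$, and $z$ has valuations $\pm v_\fp(\fb)$ above it. Let $W\in E(\cO_F/\fb)$ be the reduction of $Q$ modulo the numerator of $z$. Explicitly, it is the reduction of the $F$-rational point $(x:y\frac{1+z^2}{1-z^2}:1)$ of the plane. Then
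\[\res_\fp[Q,z]_{F_x}=2v_\fp(\fb)W.\]
Now let $c$ be a sum of $\ell^{O(1)}$ standard symbols, with data $(\fb_\nu,W_\nu)$. Take a coprime base, say $\fb_\nu=\prod\fa^{e_\nu(\fa)}$, and put $W_\fa=\sum e_\nu(\fa)W_\nu\in E(\cO_F/\fa)$. The group law over such rings can be computed in polynomial time \cite{Le2}. We have
\begin{equation}\label{E:res}
\res_\fp c=2v_\fp(\fa)W_\fa\qquad\text{for }\fp\mid\fa.
\end{equation}

\begin{lemma}\label{L:res}
The following can be done economically.
\begin{enumerate}[(a)]
\item Let $\alpha\in\{1,\pi\}$ and suppose that $\alpha\res_\fp c=0$ for all $\fp$ outside a given finite set $\cT$. Find a coprime base for the prime-to-$\cT$ parts of the $\fb_\nu$ such that $2\alpha W_\fa\equiv O$ modulo every prime dividing $\fa$.
\item Find a standard symbol that has the same residues as $c$, except at two or fewer known nonsplit primes.
\end{enumerate}
\end{lemma}
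\begin{proof}
(a) Start with any coprime base. For $t=1,2,\ldots,\lfloor\log_2N\fa\rfloor$ in turn, use (T2) to split off the part $\fa_t$ of $\fa$ at whose primes $2\alpha W_\fa$ has order $t$. By \eqref{E:res} this order divides $v_\fp(\fa)$. So the parts exhaust $\fa$, and $\fa_t$ is a $t$-th power. Replace it by its root, using (T4).

(b) From each $\fa$ remove the primes at which $2W_\fa\equiv O$. Let $\fc$ be the product of what remains, and let $W\in E(\cO_F/\fc)$ have components $W_\fa$. If $\fc=(1)$ we take a symbol with $z=1$. Otherwise $W=(x_0,y_0)$ is an affine point and $y_0$ is a unit. Lift $x_0$ to $x\in\cO_F$. The ideal $\fA=(\fc,y-y_0)$ of $\cO_F[y]\subset F_x$ has norm $\fc$ and is prime to its conjugate. Lemma~\ref{L:sample} gives $\beta$ whose divisor is $\fA$ times a prime over a nonsplit prime in each factor of $F_x$. Then $[Q,\beta/\bar\beta]_{F_x}$ is as required.
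\end{proof}

\section{Symbols and Galois cohomology}\label{S:fillings}

Let $\Sigma\subset E(\bar F)$ be a finite Galois stable set containing $O$, and let $\Lambda_\Sigma\subset\Lambda$ be its span. For $e\geq0$ we put
\[\cM_e(\Sigma)=\frac{\{(\lambda,P)\in\Lambda_\Sigma\times E(\bar F):\pi^eP=u(\lambda)\}}{\{(\pi^e\lambda,u(\lambda)):\lambda\in\Lambda_\Sigma\}}.\]
This is a free $\ZZ/\ell^e$-module, and an extension of $\Lambda_\Sigma/\pi^e$ by $M_e$. We write $(1)$ for the Tate twist. A chain $c$ supported on $\Sigma$ has a Kummer class in $H^1(F,(\Lambda_\Sigma/\pi^e)(1))$.

\begin{definition}
A \emph{filling} of $c$ of \emph{level} $e$ is a class $\xi\in H^1(F,\cM_e(\Sigma)(1))$ that maps to the Kummer class of $c$.
\end{definition}

We need to control the ramification of fillings. Let $\fp$ be a split prime, with inertia group $I$. Define $\overline\cM_e$ in the same way as $\cM_e$, with $E(\bar\FF_\fp)$ in place of $E(\bar F)$ and with the free module of $I$-coinvariants in place of $\Lambda_\Sigma$. There is a reduction map $\cM_e\to\overline\cM_e$, and $I$ acts trivially on the target. Restricting $\xi$ to $I$ thus gives a Frobenius invariant element of $\Hom(I,\overline\cM_e(1))=\overline\cM_e$. Modulo $\pi^e$, its first coordinate is the vector $v(c)$ of valuations of the components of $c$. So it has a unique representative of the form $(v(c),\rho_\fp)$, and
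\[\rho_\fp\in E(\FF_\fp),\qquad\pi^e\rho_\fp=\res_\fp c.\]
The point $\rho_\fp$ is $\cO$-linear in the pair $(\xi,c)$ and does not change if $\Sigma$ is enlarged. We call $\xi$ \emph{regular} if $\rho_\fp$ has trivial $\pi$-primary component for every split $\fp\notin S$.

\begin{lemma}\label{L:formal}
\begin{enumerate}[(a)]
\item Linear combinations of regular fillings are regular. If $t\in\ZZ$ is prime to $\ell$ and $\xi$ is a regular filling of $tc$, then $t^{-1}\xi$ is a regular filling of $c$.
\item A regular filling of $c$ of level $e-1$ gives a regular filling of $\pi c$ of level $e$.
\item If $c$ is supported on $\Sigma'\subset\Sigma$, then a regular filling on $\Sigma$ comes from one on $\Sigma'$.
\item If $\res_\fp c=0$ for all split $\fp\notin S$, then $0$ is a regular filling of level $0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Parts (a) and (d) are immediate. For (b) apply the map $(\lambda,P)\mapsto(\pi\lambda,P)$, which leaves $\rho_\fp$ unchanged. For (c), the projection of a cocycle to $(\Lambda_\Sigma/\Lambda_{\Sigma'})/\pi^e(1)$ is a coboundary, and we subtract a lift of it.
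\end{proof}

Let $e\leq j$ and put $\Omega_e(\Sigma)=F(\mu_{\ell^e},\pi^{-e}\Sigma)$. We store a filling as the table of a cocycle on $\Gal(\Omega/F)$, where $\Omega$ is the smallest extension of $\Omega_e(\Sigma)$ over which the cocycle vanishes. If $\#\Sigma=w$, then
\begin{equation}\label{E:degree}
[\Omega:F]\leq w!\,m^{O(w)}.
\end{equation}
This is why we keep track of widths.

\begin{proposition}\label{P:relations}
Given a relation of size $H$ that involves $O(\ell)$ points, all tame, one can compute a regular filling of any level $e\leq j$ in time $(m^\ell H)^{O(1)}\cL$.
\end{proposition}
\begin{proof}
Let $\Sigma$ consist of $O$ and the points involved. We first construct fillings $\xi_e$ of all levels that are compatible under $(\lambda,P)\mapsto(\lambda,\pi P)$. They are regular, because $\rho_\fp$ is then infinitely divisible by $\pi$ in the finite group $E(\FF_\fp)$.

For (I), put $\lambda=\sum\alpha_\nu(P_\nu)$ and let $\xi_e$ be the corestriction of $(\lambda,O)\otimes z$. By taking a norm we may assume that $k$ is generated by the $P_\nu$. The restriction of $\xi_e$ to $\Omega_0=\Omega_e(\Sigma)$ is then the explicit Kummer class $\sum_\iota(\iota\lambda,O)\otimes\iota z$.

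For (II), let $U=E_k\setminus\Sigma$ and $q=\ell^e$. As $U$ is an affine curve, the Hochschild--Serre spectral sequence sends $(f)\cup(g)\in H^2(U,\mu_q^{\otimes2})$ to a class in $H^1(k,H^1(U_{\bar F},\mu_q)(1))$. An element of $H^1(U_{\bar F},\mu_q)$ is represented by a function $h$ with $\dv h=\lambda-qB$, where $\lambda$ is supported on $\Sigma$. We map it to $(\lambda,\bar\pi^eu(B))\in\cM_e(\Sigma)$. The first coordinate is the residue map along $\Sigma$, and the residues of $(f)\cup(g)$ are the tame symbols. After fixing the sign and corestricting to $F$, we obtain compatible fillings $\xi_e$.

We compute their restriction to $\Omega_0=k\,\Omega_e(\Sigma)$. Let $\phi=\pi^e\colon E\to E$. Lift the divisor of $f$ through $\phi$, and correct the lift by a divisor $(O)-(T')$ with $T'\in M_e$ to make it principal. This gives $f=a\,N_\phi(\tilde f)$ with $a\in\Omega_0^\times$ and $\tilde f\in\Omega_0(E)^\times$. By the projection formula,
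\[(f)\cup(g)=(a)\cup(g)+\phi_*\big((\tilde f)\cup(\phi^*g)\big).\]
If $\dv\tilde h=\tilde\lambda-q\tilde B$ with $\tilde\lambda$ supported on $\phi^{-1}\Sigma$, then $N_\phi\tilde h$ maps to $(\phi_*\tilde\lambda,u(\tilde\lambda))$. This depends only on the residues of $\tilde h$. Hence the restriction of $\xi_e$ is the sum, over the embeddings of $k$, of the classes
\[(\dv g,O)\otimes a+\sum_{P\in\phi^{-1}\Sigma}\big((\phi P),P\big)\otimes\partial_P(\tilde f,\phi^*g).\]

In both cases we know the restriction as an element of $\cM_e(\Sigma)\otimes\Omega_0^\times$. Adjoining $\ell^e$-th roots of its $\#\Sigma+1$ coordinates gives a Galois extension $\Omega/F$, satisfying \eqref{E:degree}, over which $\xi_e$ vanishes. All its generators have polynomial size, so it can be constructed in the time allowed \cite{Le}. By linear algebra we find a cocycle on $\Gal(\Omega/F)$ that fills the relation and has the prescribed restriction. It may differ from $\xi_e$. But the points are tame, so the ramification indices of $\Omega_0/F$ at split primes are prime to $\ell$. Hence the restriction to $\Omega_0$ determines every $\rho_\fp$, and our cocycle is regular too.
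\end{proof}

We will combine many fillings in succession, so we have to check that their sizes do not compound.

\begin{lemma}\label{L:combine}
Consider a sequence of $N$ operations, each an application of Proposition~\ref{P:relations} or Lemma~\ref{L:formal} to at most two fillings. Suppose that all levels are at most $j$, all sets $\Sigma$ have $O(\ell)$ points, and all chains and relations have size at most $H$. Then the sequence can be carried out in time $(Nm^\ell H)^{O(1)}\cL$.
\end{lemma}
\begin{proof}
Apart from linear algebra, Lemma~\ref{L:formal} only requires us to form composita, possibly with a field $\Omega_e(\Sigma)$, and to pass to subfields. With each field we store an order $A$ that is stable under the Galois group over $F$. Let $\delta(A)$ be the least positive integer with $\delta(A)A^\vee\subset A$, where $A^\vee$ is the trace dual.

In a compositum we use $AA'$. This is the projection of $A\otimes A'$ to a factor, and its dual is the intersection of that factor with $A^\vee\otimes A'^\vee$. So $\delta(AA')$ divides $\delta(A)\delta(A')$. In a subfield $k$ we use $A\cap k$, whose dual is the trace of $A^\vee$. Since the trace of $A$ lies in $A\cap k$, we see that $\delta(A\cap k)$ divides $\delta(A)$. In our application each filling is used only once, and we assume this here. Then $\log\delta$ is always at most the sum of its values for the $O(N)$ fields constructed directly. We have $|\disc A|\leq\delta(A)^{\operatorname{rank}A}$, and nonzero algebraic integers have Minkowski length at least $1$. So after each operation, a reduced basis of $A$ has a multiplication table of size $(Nm^\ell H)^{O(1)}\cL$, by \eqref{E:degree}.
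\end{proof}

\section{Division by $\pi$: the first step}

In this section we solve a norm equation over $F_x$. The discriminant of $F_x$ is huge and unfactored, so we descend the corresponding algebra to $F_1$.

\begin{lemma}\label{L:small}
Let $B\simeq\Mat_\ell(F_1)$ be given by structure constants over $\QQ$ of size $O_\ell(\log n)$. Then a zero divisor of $B$ can be found in expected time $\cL$.
\end{lemma}
\begin{proof}
A maximal \'etale subalgebra yields a Galois extension $\Omega/F_1$, an isomorphism $B\otimes\Omega\simeq\Mat_\ell(\Omega)$, and hence a cocycle with values in $\mathrm{PGL}_\ell(\Omega)$. After enlarging $\Omega$ we lift its values to $\mathrm{SL}_\ell(\Omega)$ and obtain an obstruction $\epsilon\in H^2(\Gal(\Omega/F_1),\mu_\ell)$. All of this has degree $O_\ell(1)$ and size $O_\ell(\log n)$.

Let $\cT$ contain the primes of $F_1$ above $\ell$, those that ramify in $\Omega$, and generators of $\Cl(F_1)$. Then $H^2(G_\cT,\mu_\ell)$ injects into the Brauer group of $F_1$, so $\epsilon$ vanishes in it. Hence $\epsilon$ is the transgression of an invariant class $\beta\in\Omega^\times/\Omega^{\times\ell}$ whose valuations outside $\cT$ are divisible by $\ell$. We find $\beta$ by (T3) and linear algebra. Over $\Omega(\beta^{1/\ell})$ the lifts can be corrected to a cocycle, and Hilbert's Theorem~90 gives an isomorphism $B\simeq\Mat_\ell(F_1)$.
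\end{proof}

\begin{proposition}\label{P:norm}
Let $[Q,z]_{F_x}$ be a standard symbol such that $z$ is a unit outside a given list of nonsplit primes. Let $k_1=F_x\otimes_FF_1$ and let $k_2=k_1[Q']$ be the \'etale algebra of solutions to $\pi Q'=Q$. Then one can economically find $y\in k_2^\times$ with norm $z$ to $k_1$. In particular,
\[[F_1:F]\,[Q,z]_{F_x}=[Q,y]_{k_2}\sim\pi[Q',y]_{k_2}.\]
\end{proposition}
\begin{proof}
The cup product of the Kummer classes of $Q$ and $z$ lies in $H^2(F_x,M_1(1))$. It is invariant under conjugation, so it comes from $H^2(F,M_1(1))$. It vanishes at split primes because both factors are unramified there. At a nonsplit prime the group $H^2(F_\fp,M_1(1))$ is dual to $H^0(F_\fp,\Hom(M_1,\ZZ/\ell))=0$. So the class is everywhere locally trivial, and $z$ is a norm from the cyclic extension $k_2/k_1$.

\emph{A Kummer generator.} Let $T'$ generate $E[\bar\pi]$. If $Q=\pm T'$ then $k_2/k_1$ splits and there is nothing to do. Otherwise let $h$ have divisor $\ell(T')-\ell(O)$. By the Weil pairing, $k_2$ is obtained by adjoining an $\ell$-th root of $h(Q)/h(-Q)$. Away from $2\ell D$, this element generates the $\ell$-th power of the quotient of the denominator ideals of $Q-T'$ and $Q+T'$. By Lemma~\ref{L:sample} we can multiply it by an $\ell$-th power to get an element $a_1$ that is a unit outside known primes. Put $a=(a_1/\bar a_1)^2$ and $b=z^2$. Let $\zeta\in F_1$ be a primitive $\ell$-th root of unity. The $k_1$-algebra with generators $U,V$ and relations
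\[U^\ell=a,\qquad V^\ell=b,\qquad VU=\zeta UV\]
is split. Conjugation extends to an automorphism $\tau$ of it with $\tau U=U^{-1}$ and $\tau V=V^{-1}$. The fixed algebra $B$ is central simple of odd degree $\ell$ over $F_1$ and is split by $k_1$, so $B\simeq\Mat_\ell(F_1)$.

\emph{A maximal order.} Let $A_0$ be obtained from $\cO_{F_1}$ by inverting $2\ell$ and the rational primes below all the known primes. Let $A\subset k_1$ be a quadratic $A_0$-order containing $a_1/\bar a_1$ and $z$. Then $\cA=A[U,V]$ is an Azumaya algebra over $A$. Let $\fd\subset A$ be the ideal generated by the elements of trace zero. Conjugation is trivial modulo $\fd$, so $a\equiv b\equiv1\pmod\fd$. Thus $\cA/\fd\cA$ is a matrix algebra, acting on functions on $\ZZ/\ell$ by multiplication and shift operators, and $\tau$ acts on it as conjugation by the parity operator $w$. Put $e_\pm=(1\pm w)/2$ and let $\cA'$ be the right order of the left ideal $\cA e_++\fd\cA$.

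We claim that $\cA'\cap B$ is Azumaya over $A_0$. Away from $\fd$ this is Galois descent. In the completion at a prime below $\fd$ we have $A=A_0[\sqrt d]$ and $\fd=(\sqrt d)$. There $a$ and $b$ have $\ell$-th roots of norm $1$ that are $1$ modulo $\fd$. Dividing $U$ and $V$ by them, we get $\cA=\Mat_\ell(A_0)\otimes A$, with $\tau$ acting as conjugation by $w$ on the first factor. For $g=e_++\sqrt d\,e_-$ we have $\cA'=g^{-1}\cA g$ and $\tau g=wg$. So the fixed ring is $g^{-1}\Mat_\ell(A_0)g$, as claimed. Applying (T1) at the known primes, we obtain a maximal order of $B$.

\emph{A zero divisor.} Use the same operators, scaled by $\ell$-th roots of $a$ and $b$, to identify $B\otimes\RR$ with a product of copies of $\Mat_\ell(\CC)$. The maximal order is a lattice of covolume $O_\ell(|\disc F_1|^{\ell^2/2})=n^{O_\ell(1)}$. Compute a reduced basis, as in \cite{IRS}. If no basis element is a zero divisor, then all have nonzero integral norm and hence length at least $1$. Then all have length $n^{O_\ell(1)}$, so the structure constants have size $O_\ell(\log n)$ and Lemma~\ref{L:small} applies.

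In either case we obtain a left ideal of $B$ of dimension $r\ell$, with $0<r<\ell$. Over $k_1$ it becomes a free module of rank $r$ over $k_1[U]\simeq k_2$. The element $V$ acts semilinearly on it, and the determinant of its matrix has norm $b^r=z^{2r}$. Since $z^\ell$ is the norm of $z$ and $2r$ is prime to $\ell$, we get $y$. We have used a bounded number of economical operations.
\end{proof}

\section{Higher divisions}\label{S:recursion}

\begin{definition}
Let $0\leq e\leq j$. A \emph{problem of level $e$} is a sum $c$ of three standard symbols, together with a finite list $\cP$ of nonsplit primes that includes those dividing $2\ell D$, such that
\begin{equation}\label{E:problem}
\res_\fp c=0\ \text{ for }\fp\notin\cP\cup S,\qquad\res_\fp c\in\pi^eE(\FF_\fp)\ \text{ for }\fp\in S.
\end{equation}
\end{definition}

A longer sum $c_1+\cdots+c_N$ of standard symbols that satisfies \eqref{E:problem} can be broken up into problems. Let $a_\nu$ be the standard symbol that Lemma~\ref{L:res}(b) attaches to $c_1+\cdots+c_\nu$, and let $a_0=0$. Then
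\begin{equation}\label{E:telescope}
c_1+\cdots+c_N=\sum_{\nu=1}^N(a_{\nu-1}+c_\nu-a_\nu)+a_N.
\end{equation}
Each of the $N+1$ terms on the right is a problem of level $e$, once we add at most four primes to $\cP$.

\begin{proposition}\label{P:step}
Let $c$ be a problem of level $e\geq1$ and size $H$, and let $t=64[F_1:F]$. One can pass from $tc$ to $0$ in $\ell^{O(1)}$ moves, each of which subtracts either a multiple of a relation or $\pi$ times a problem of level $e-1$. All chains and relations that occur involve $O(\ell)$ points, all tame, and have size at most $\ell^{O(\log\ell)}H+s^{O(1)}\cL$. The moves can be found in expected time $(H+s)^{O(1)}\cL$.
\end{proposition}
\begin{proof}
\emph{Step 1: removing the unknown primes.} Write $c=\sum_{\nu=1}^3[Q_\nu,z_\nu]_{F_{x_\nu}}$. Then $8c$ is the sum of the chains $\sum_\nu[Q_\nu,z_\nu^2]_k$, where $k$ runs through the field factors of $F_{x_1}\otimes F_{x_2}\otimes F_{x_3}$. Fix such a $k$. For $\lambda\in\ZZ^3$ we write $\lambda Q=\sum\lambda_\nu Q_\nu$.

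Apply Lemma~\ref{L:res}(a) with $\alpha=1$ and $\cT=\cP\cup S$. In an order of $k$, take a coprime base for the resulting ideals $\fa$, the elements $z_\nu$, and the individual primes above $\cT$. Away from $\cP$ we obtain factorizations $(z_\nu^2)=\prod\fA^{\lambda_\nu(\fA)}$. If $\fA$ occurs in $\fa$ with exponent $f>0$, then modulo each prime dividing $\fA$ we have $\lambda(\fA)Q\equiv2fW_\fa\equiv O$. If $\fA$ is a prime above $\fp\in S$, then $\lambda(\fA)Q$ reduces to a multiple of $\res_\fp c$, which is divisible by $\pi$.

Write $\lambda(\fA)=\mu(\fA)+\ell\lambda'(\fA)$ with $\mu(\fA)\in\{0,\ldots,\ell-1\}^3$. For each of the $\ell^3$ values of $\mu$, let $\fA_\mu$ be the product of the $\fA$ with $\mu(\fA)=\mu$. Choose $P_\mu$ with $\pi P_\mu=\mu Q$, in $E(k)$ if possible, and put $k_\mu=k(P_\mu)$. The degree of $k_\mu/k$ is $1$ or $\ell$.

We construct an ideal $\fB_\mu$ of $k_\mu$ with norm $\fA_\mu$. We may suppose that the degree is $\ell$. A prime $\fP\mid\fA_\mu$ is unramified in $k_\mu$, and the primes above it correspond to the Frobenius orbits on the fibre of $\pi$ over $\mu Q\bmod\fP$. Above $S$ there is a fixed point, and we pick the corresponding prime. For the other $\fA$, the point $-\bar\pi\lambda'(\fA)Q\in E(k)$ reduces to a fixed point at every $\fP\mid\fA$. So the part of $\fA$ in $k_\mu$ at which $P_\mu\equiv-\bar\pi\lambda'(\fA)Q$ has norm $\fA$. We extract it by (T2). The auxiliary point has polynomial size and does not enter the output.

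As $k_\mu$ has odd degree over a multiquadratic extension of $F$, the hypothesis of Lemma~\ref{L:sample}(a) holds. Up to primes over known nonsplit primes, we thus find generators $y_\mu$ of $\fB_\mu$ and $u_\nu$ of $\prod\fA^{\lambda'_\nu(\fA)}$. The elements
\[z'_\nu=z_\nu^2\,u_\nu^{-\ell}\prod_\mu N_{k_\mu/k}(y_\mu)^{-\mu_\nu}\]
are units outside known nonsplit primes, and relations of type (I) give
\begin{equation}\label{E:step1}
\sum_\nu[Q_\nu,z_\nu^2]_k\sim\sum_\nu[Q_\nu,z'_\nu]_k+\pi\sum_\nu[\bar\pi Q_\nu,u_\nu]_k+\pi\sum_\mu[P_\mu,y_\mu]_{k_\mu}.
\end{equation}

\emph{Step 2: division.} By \eqref{E:normone}, twice $[Q_\nu,z'_\nu]_k$ is equivalent to a standard symbol to which Proposition~\ref{P:norm} applies. So $16[F_1:F]c$ is equivalent to $\pi$ times a sum of $\ell^{O(1)}$ symbols of the kind treated in Lemma~\ref{L:euclid}. That lemma gives
\[tc\sim\pi c',\]
where $c'$ is a sum of $\ell^{O(1)}$ standard symbols.

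\emph{Step 3: correcting the residues.} Relations have residue zero, so $\pi\res_\fp c'=t\res_\fp c$. For $\fp\in S$ we have $M_1\subset\pi^jE(\FF_\fp)$, and hence $\res_\fp c'\in\pi^{e-1}E(\FF_\fp)$. For $\fp\notin\cP\cup S$ we only know that $\res_\fp c'$ is killed by $\pi$.

Apply Lemma~\ref{L:res}(a) to $c'$ with $\alpha=\pi$. For $0<r<\ell$ let $\fD_r$ be the product of the parts of the ideals $\fa\cO_{L_1}$ at which $2W_\fa\equiv rT$, and put $\fD=\prod\fD_r^r$. The primes above $S$ generate $\Cl(L_1)/\ell$. So by (T3) we can economically find $b\in L_1^\times$ such that the valuations of $b^{16}\fD$ outside $S$ are divisible by $\ell$. A split prime has four primes of $L_1$ above it, so \eqref{E:res} shows that
\[\res_\fp\big(c'+4[T,b]_{L_1}\big)=0\qquad\text{for split }\fp\notin S.\]
At nonsplit $\fp\notin\cP$ both residues vanish, because $E(\FF_\fp)[\pi]=0$. At $S$ we have only added elements of $M_1$. Moreover, $\pi[T,b]_{L_1}$ is a relation. After applying Lemma~\ref{L:euclid} to $4[T,b]_{L_1}$, we may therefore assume that $c'$ satisfies \eqref{E:problem} at level $e-1$. We break it up as in \eqref{E:telescope}.

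\emph{Step 4: the order of the moves.} Once all these data have been computed, we order the moves as follows. Each relation of type (I) in \eqref{E:step1}, in Proposition~\ref{P:norm} or in Step~3 creates one term $\pi[P,y]$. Before creating the next such term, we transform this one into standard symbols $\pi c_\nu$ and absorb them one at a time, replacing $\pi(a_{\nu-1}+c_\nu)$ by $\pi a_\nu$. At the end we subtract $\pi a_N$. At any moment the support consists of the points $\pm Q_\nu$, the points of one symbol $a_\nu$, and the $O(\ell)$ points of a single application of Lemma~\ref{L:euclid}.

Each $a_\nu$ is computed directly from $c_1,\ldots,c_\nu$ and not from $a_{\nu-1}$. So every object arises from $c$ by $O(\log\ell)$ successive economical operations, which gives the bounds on size and time.
\end{proof}

\begin{corollary}\label{C:fill}
A regular filling of level $e$ of a problem of level $e$ and size $H$ can be computed in expected time $(m^\ell sH)^{O(1)}\cL$.
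\end{corollary}
\begin{proof}
Apply Proposition~\ref{P:step} recursively. We obtain a tree of depth $e\leq j$ with $\ell^{O(j)}=m^{O(1)}$ problems and relations, all of size at most $m^{O(\log\ell)}(H+s^{O(1)}\cL)$. Problems of level $0$ are filled by Lemma~\ref{L:formal}(d) and relations by Proposition~\ref{P:relations}. To fill any other problem $c$, we go through its moves in reverse. We add the filling of each move, using Lemma~\ref{L:formal}(b) for the subproblems, and then shrink $\Sigma$ to the current support by Lemma~\ref{L:formal}(c). This yields a regular filling of $tc$, and we divide by $t$. Each filling is used once, so Lemma~\ref{L:combine} bounds the time.
\end{proof}

Let $X_e(S)\subset H^1(F,M_e(1))$ be the group of classes that are unramified at all split primes outside $S$.

\begin{proposition}\label{P:generate}
Generators of $X_j(S)$ can be computed in expected time $(m^\ell s)^{O(1)}\cL$.
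\end{proposition}
\begin{proof}
The group $X_1(S)$ is generated by the corestrictions of the classes $T\otimes b$, where $b\in L_1^\times$ has valuations divisible by $\ell$ outside $S$. We find a generating set of such $b$ by (T3). The chain $[T,b]_{L_1}$ has residue zero outside $S$ and residues in $M_1$ at $S$, so it satisfies \eqref{E:problem} for every $e\leq j$. By Lemma~\ref{L:euclid}, equation \eqref{E:telescope} and Corollary~\ref{C:fill} we compute a regular filling of level $e$, with $\Sigma=M_1$.

The map $(\lambda,P)\mapsto\pi P$ is well defined from $\cM_e(M_1)$ to $M_e$. It sends the filling to a class in $H^1(F,M_e(1))$ whose image under $\pi^{e-1}$ is the corestriction of $T\otimes b$. Its ramification at a split $\fp\notin S$ is $\pi\rho_\fp$, which is zero by regularity. We have thus lifted generators of $X_1(S)$ to $X_e(S)$. The sequences $X_{e-1}(S)\to X_e(S)\to X_1(S)$ are exact, so the images of these lifts for $e=1,\ldots,j$ generate $X_j(S)$.
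\end{proof}

\section{Units and Selmer groups}\label{S:selmer}

The module $M_j(1)$ is not the one that occurs in a descent on $E_n$. However, the cohomology of both is described by the units of $L=L_j$, and Proposition~\ref{P:generate} suffices to find these units.

Put $\gamma=1+\ell$ and write $\Gal(L/F)=\mu_4\times\langle\sigma\rangle$ with $\psi(\sigma)=\gamma^{-1}$. The group ring $R=\ZZ_\ell[\langle\sigma\rangle]$ is local. For $\theta=\sigma-\gamma$ we have $R/\theta R\simeq\ZZ/m$. So $\theta\theta'=m$ for some $\theta'\in R$. We also have $\theta^{jm}\in mR$.

Let $Y$ be the $\eta$-eigenspace of $L^\times\otimes\ZZ_\ell$ under $\mu_4$. Define $Y_S$ and $J^S$ in the same way from the $S$-units of $L$ and the fractional ideals prime to $S$. We write these torsion-free $R$-modules additively, and represent their elements by elements and ideals of $L$ that project to them. Only split primes contribute to $J^S$.

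The extension $L/L_1$ is cyclic of $\ell$-power degree. It is ramified at only one prime, and totally so. Hence the norm identifies the $\sigma$-coinvariants of $\Cl(L)\otimes\ZZ_\ell$ with $\Cl(L_1)\otimes\ZZ_\ell$. By Nakayama's lemma the primes above $S_0$ generate $\Cl(L)\otimes\ZZ_\ell$, and we have an exact sequence
\begin{equation}\label{E:units}
0\to Y_S\to Y\xrightarrow{\ \dv\ }J^S\to0.
\end{equation}
We can compute $\cO_L$ by (T1), since $E_n[\pi^j]$ is \'etale away from $2\ell n$.

As $\mu_\ell\not\subset L$, restriction to $L$ gives
\[X_j(S)\simeq\{y\in Y/mY:\theta y=0\text{ and }\dv y\in mJ^S\}.\]
Hilbert's Theorem~90 turns a stored cocycle into an element $y\in L^\times$. By extracting roots we then compute
\[w=\theta y/m\in Y\qquad\text{and}\qquad\fD=(\dv y)/m\in J^S.\]
By \eqref{E:units} there is a $v\in Y$ with $\dv v=\fD$, although we do not know it yet. Then $w-\theta v\in Y_S$, and
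\begin{equation}\label{E:onto}
X_j(S)\to Y_S/\theta Y_S,\qquad y\mapsto w-\theta v
\end{equation}
is a well-defined homomorphism. It is surjective, since for $u\in Y_S$ it sends $\theta'u$ to $u$.

\begin{lemma}\label{L:pip}
Given $\fD_0\in J^{S_0}$ of size $H$, one can find $v\in Y$ with $\dv v\equiv\fD_0\pmod{mJ^{S_0}}$ in expected time $(m^\ell H)^{O(1)}\cL$.
\end{lemma}
\begin{proof}
By Lemma~\ref{L:sample}(b) we write $\fD_0=\dv y_0-\fQ$, where $\fQ$ lies over a prime $\fq$ of $F$ that splits completely in $L_{j+1}$. If $\fq\in S_0$ we are done. Otherwise put $S=S_0\cup\{\fq\}$, so that $s\leq(m\log n)^{O(1)}$ and $J^{S_0}=R\fQ\oplus J^S$. For each generator of $X_j(S)$ given by Proposition~\ref{P:generate} we compute $w$ and $\fD$ as above, and write
\[\dv w=r\fQ+\theta\fD\quad\text{in }J^{S_0},\text{ with }r\in R.\]
The map $Y_S\to R\fQ$ is onto by \eqref{E:units}. Since \eqref{E:onto} is onto as well, $r$ is a unit for one of the generators. Hence
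\[\fD_0=\dv(y_0-r^{-1}w)+\theta r^{-1}\fD.\]
We repeat the process with $\fD$ in place of $\fD_0$, keeping the coefficients in $R/mR$. After $jm$ rounds the remainder is divisible by $m$. The size of $\fQ$ does not depend on that of $\fD_0$, so sizes do not grow from round to round.
\end{proof}

\begin{proof}[Proof of Theorem~B]
Compute generators of $X_j(S_0)$ and the corresponding pairs $(w,\fD)$. Lemma~\ref{L:pip} gives elements $v$ with $\dv v\equiv\fD$ modulo $m$. They differ from exact solutions by elements of $Y_{S_0}+mY$. By \eqref{E:onto} and Nakayama's lemma, the elements $w-\theta v$ generate the $R$-module $Y_{S_0}/mY_{S_0}\subset L^\times/L^{\times m}$.

Complex conjugation exchanges the $\pi$-part and the $\bar\pi$-part of $\Sel^m(E_n/K)$, so $\Sel^m(E_n/\QQ)\simeq\Sel^{\bar\pi^j}(E_n/K)$. The Weil pairing gives $E_n[\bar\pi^j]=\Hom(E_n[\pi^j],\mu_m)$, and hence
\[H^1(K,E_n[\bar\pi^j])\simeq\{x\in L^\times/L^{\times m}:gx=x^{\psi(g)}\text{ for all }g\in\Gal(L/K)\}\subset Y/mY.\]
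We determine the local conditions. At primes of good reduction not dividing $\ell$, the class must be unramified. At the other primes not dividing $\ell$ the local cohomology group vanishes. By Lemma~\ref{L:bad} we have $E_n(K_{\bar\pi})[\pi]=0$, so $E_n(K_{\bar\pi})/\pi^j=0$. By local duality there is then no condition at $\bar\pi$. By conjugation $E_n(K_\pi)/\bar\pi^j=0$, so the class must be trivial at $\pi$. This can be tested over the completion of $L$, because the decomposition group acts nontrivially on $E_n[\bar\pi]$.

So the Selmer group consists of those $x\in Y_{S_0}/mY_{S_0}$ that transform by $\psi$, have valuations divisible by $m$ above $S_0$, and are $m$-th powers at the prime above $\pi$. These are linear conditions on our generators, which we can write down in polynomial time. It remains to find the relations among the generators. Since $m$ is odd, an element of $L$ that is an $m$-th power in $L(\mu_m)$ is one in $L$. By \cite{LO}, the relations are therefore detected by $m$-th power residue symbols at the primes of polynomially bounded norm at which all generators are units. Linear algebra over $\ZZ/m$ now gives the structure of the Selmer group. The total expected time is $m^{O(\ell)}\cL$.
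\end{proof}

\section{Comparison of the methods}

We end with an informal comparison with the class group problem that is treated alongside $\Sha(E_p)$ in \cite{BH}. Gauss's algorithm can go to any depth because a square root of an ideal class is again an ideal class, and can be reduced. A higher descent on $E_n$ produces curves of growing degree, and no comparable reduction is available for them. Symbols on $E$ do have one. Division by $\pi$ raises the degree of the points, Weil reciprocity lowers it again, and the Chinese remainder theorem merges the pieces.

The price is a Tate twist, which we removed in Section~\ref{S:selmer}. That step uses the fact that $L_j/L_1$ is cyclic, so it does not apply to curves without complex multiplication.

The exponent $C\ell$ in Theorem~B comes from the width $O(\ell)$ in Lemma~\ref{L:euclid}, through \eqref{E:degree}. A smaller width would give a faster algorithm. Whether Tunnell's criterion can be tested classically in time polynomial in $\log n$, even for primes, remains open.

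\end{document}
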